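\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{url}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\ed}{\mathsf{ed}}
\newcommand{\lcp}{\mathsf{lcp}}
\newcommand{\pre}{\mathsf{pre}}
\newcommand{\suf}{\mathsf{suf}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\Ball}{\mathsf{Ball}}
\newcommand{\Connect}{\mathsf{Connect}}
\newcommand{\W}{\mathcal{W}}

\title{Deterministic polylogarithmic approximation of edit distance\\ in near-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given two strings of total length $n$, the edit distance problem asks for the least number of
insertions, deletions and substitutions that turn one into the other.
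Andoni, Krauthgamer and Onak (FOCS 2010) approximate this number within a polylogarithmic factor
in $O(n^{1+\epsilon})$ time, and later work reaches a constant factor.
All of these algorithms are randomized.
The best deterministic factor known to us for this running time is the polynomial
$n^{(1-\epsilon)/3+o(1)}$ of Batu, Erg\"un and Sahinalp (SODA 2006).
In this paper we give, for every fixed $\epsilon>0$, a deterministic
$(\log n)^{O(1/\epsilon^2)}$-approximation that runs in $O(n^{1+\epsilon})$ time.
The algorithm builds a data structure of $O(n\log^3 n)$ words that approximates the edit distance
between any two substrings, within the same factor, in $O(\log^2 n)$ time.
One step of our method resembles the best-match reduction that Tanimura et al.\ (CPM 2016)
use for deterministic longest common extension queries.
\end{abstract}

\section{Introduction}

Given two strings $x$ and $y$, their \emph{edit distance} $\ed(x,y)$ is the least number of
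insertions, deletions and substitutions of single symbols that turn $x$ into $y$.
It is the basic measure of similarity in sequence alignment, file comparison and approximate pattern matching.

For strings of total length $n$, dynamic programming finds the distance in $O(n^2)$ time~\cite{WF},
and the exponent cannot be lowered unless the Strong Exponential Time Hypothesis fails~\cite{BI}.
With longest common extension (LCE) queries, a distance of $k$ can be found in $O(n+k^2)$ time~\cite{LV,LMS},
which yields a $\sqrt n$-approximation in linear time.

A long line of work has looked for better factors in near-linear time.
Batu et al.~\cite{BES} obtained $n^{(1-\epsilon)/3+o(1)}$ in $\tilde O(n^{1+\epsilon})$ time.
The factor then became subpolynomial~\cite{AO}, polylogarithmic~\cite{AKO} and constant~\cite{AN20},
and a recent preprint gives an approximation scheme in almost-linear time~\cite{OAI}.
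However, each improvement after~\cite{BES} uses randomness, either to hash substrings or to choose the few
substrings that will be compared.
As far as we know, the polynomial factor of Batu et al.\ is still the best published bound for a
deterministic near-linear algorithm.
It is not clear in advance that the gap can be closed: for the related longest common subsequence
problem, a deterministic constant-factor approximation in strongly subquadratic time would imply new circuit
lower bounds~\cite{AR}.

\medskip
We show that a polylogarithmic factor does not require randomness. We make two contributions.
\begin{enumerate}
\item For every integer $1\le\tau\le(\log n)^{1/4}$, we preprocess a string deterministically in
$n^{1+O(1/\tau)}$ time into a structure of size $O(n\log^3 n)$. It approximates the edit distance
between any two substrings within a factor $(\log n)^{O(\tau^2)}$ in $O(\log^2 n)$ time.
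\item We deduce deterministic approximations of the edit distance of two strings within
$(\log n)^{O(1/\epsilon^2)}$ in $O(n^{1+\epsilon})$ time, and within $2^{O((\log\log n)^3)}$ in
$n^{1+o(1)}$ time.
\end{enumerate}
Table~\ref{table:comparison} places these bounds among the earlier ones.
We do not reach the constant factor of the best randomized algorithms, and our exponent of $\log n$
is $O(1/\epsilon^2)$ where that of~\cite{AKO} is $O(1/\epsilon)$.

We take the notion of a best match, and its notation, from the deterministic LCE structure of Tanimura et al.~\cite{TIBIPT}, which repeatedly
applies a reduction of Bille et al.~\cite{BGKLV}: a string is replaced by its best match in a class of strings.
Several other ideas are also borrowed.
Treating all substrings in order of length, and passing through a sparse graph after each stage, is due to
Andoni and Onak~\cite{AO}, who build on Ostrovsky and Rabani~\cite{OR}.
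Frequent and rare substrings are handled separately by Chakraborty et al.~\cite{CDGKS}, and a recursion that
either finds a dense cluster or splits the point set appears in Indyk's near neighbour structure~\cite{Indyk}.
We use ball growing as in~\cite{AP,ABCP}, and distances to cluster boundaries as in~\cite{Rao}.
The work closest to our Section~\ref{sec:connect} is the randomized near neighbour structure of Andoni and
Shekel Nosatzki~\cite{AN25}, which has a polylogarithmic factor for edit distance.
That section can be read as a deterministic, offline counterpart.
We prove everything that we need.

Section~\ref{sec:prelim} fixes notation.
Section~\ref{sec:structure} recalls the best-match reduction and describes our structure and its queries.
The construction, which is the main part of the paper, is in Section~\ref{sec:build}.
Section~\ref{sec:appl} gives consequences for alignments, approximate LCE queries and pattern matching.

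\begin{table}
\begin{center}
\caption{Algorithms for edit distance. Polylogarithmic factors in the running times are omitted.}
\label{table:comparison}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|l|}\hline
Factor & Time & Deterministic & Reference\\\hline
$1$ & $n^2$ & yes & \cite{WF}\\\hline
$\sqrt n$ & $n$ & yes & \cite{LV,LMS}\\\hline
$n^{(1-\epsilon)/3+o(1)}$ & $n^{1+\epsilon}$ & yes & \cite{BES}\\\hline
$2^{O(\sqrt{\log n\log\log n})}$ & $n^{1+o(1)}$ & no & \cite{AO}\\\hline
$(\log n)^{O(1/\epsilon)}$ & $n^{1+\epsilon}$ & no & \cite{AKO}\\\hline
$O(1)$ & $n^{12/7}$ & no & \cite{CDGKS}\\\hline
$O_\epsilon(1)$ & $n^{1+\epsilon}$ & no & \cite{AN20}\\\hline
$1+\epsilon$ & $n^{1+o(1)}$ & no & \cite{OAI}\\\hline
$(\log n)^{O(1/\epsilon^2)}$ & $n^{1+\epsilon}$ & yes & Corollary~\ref{cor:main}\\\hline
$2^{O((\log\log n)^3)}$ & $n^{1+o(1)}$ & yes & Corollary~\ref{cor:main}\\\hline
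\end{tabular}
\end{center}
\end{table}

\section{Preliminaries}
\label{sec:prelim}

Let $S=S[0]\cdots S[n-1]$ be a string over an ordered alphabet whose symbols can be compared in constant time.
We work on a RAM with $\Theta(\log n)$-bit words, take logarithms to base $2$, and assume that $n$
exceeds a suitable constant.
We put $S[i]=0$ for $i<0$ and for $i\ge n$.

A \emph{fragment} is a substring of $S$, extended in this way, that is given by its endpoints.
We use the same letter for a fragment and for the string it spells.
A \emph{$b$-window} is a fragment of length $b$.
For $b\le n$, let $\W_b$ be the set of $b$-windows that start in $[-b+1..n]$, so $|\W_b|\le 2n$.
Any other $b$-window spells $0^b$ and is identified with the one that starts at $n$.
If $|x|\ge b$, then $\pre_b(x)$ and $\suf_b(x)$ denote the prefix and the suffix of $x$ of length $b$.
A \emph{splitting} of $x$ is a factorization $x=x_1\cdots x_s$ into possibly empty pieces.
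Its $a$th \emph{cut}, for $1\le a<s$, is the number $|x_1\cdots x_a|$.

Edit distance is a metric, and $\bigl||x|-|y|\bigr|\le\ed(x,y)\le\max\{|x|,|y|\}$.
Moving one endpoint of a fragment by one position changes it by one edit.
We also use the following standard facts.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] $\ed(xx',yy')\le\ed(x,y)+\ed(x',y')$.
\item[(b)] For every splitting $x=x_1\cdots x_s$ and every $y$, there is a splitting $y=y_1\cdots y_s$ with
$\sum_a\ed(x_a,y_a)=\ed(x,y)$. Corresponding cuts differ by at most $\ed(x,y)$.
\item[(c)] If $|x|,|y|\ge b$, then $\ed(\pre_b(x),\pre_b(y))\le2\,\ed(x,y)$, and likewise for $\suf_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), concatenate two alignments.
For (b), cut an optimal alignment at the boundaries of the pieces of $x$, and use
$\bigl||x_a|-|y_a|\bigr|\le\ed(x_a,y_a)$.
For (c), part (b) gives a prefix $y_1$ of $y$ with $\ed(\pre_b(x),y_1)\le\ed(x,y)$.
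Its length differs from $b$ by at most $\ed(x,y)$, so $\ed(y_1,\pre_b(y))\le\ed(x,y)$.
\end{proof}

Distances are grouped by the thresholds $\Gamma=\{0\}\cup\{2^i\mid i\ge0,\ 2^i\le n\}$.
For any integer $0\le k\le\max\Gamma$, the least $g\in\Gamma$ with $g\ge k$ satisfies $g\le 2k$.

Graphs are undirected and have non-negative integer weights.
We write $\dist_G$ for the shortest-path distance in $G$, and $\Ball_G(v,\rho)$ for the set of vertices
at distance at most $\rho$ from $v$.

\section{Data Structure and Query Computation}
\label{sec:structure}

\subsection{The Best-Match Reduction~\cite{BGKLV,TIBIPT}}

For a position $j$ and a class $T$ of positions, these LCE structures store the member $\pi(j,T)$ of $T$
whose suffix shares the longest prefix with that of $j$, together with the length $L(j,T)$ of this prefix.
For every $i\in T$, one then has $\lcp(i,j)=\min\{\lcp(i,\pi(j,T)),L(j,T)\}$.
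Tanimura et al.\ apply this identity along a chain of logarithmically many classes, halving a
distance at every step.
They can do so because a step loses nothing, even when $\pi(j,T)$ is a poor match for $j$.

For edit distance, replacing a string by a nearby one usually costs a constant factor through the triangle
inequality, and logarithmically many replacements cost a polynomial factor.
To avoid this, we measure every match \emph{relative to the best one}.

Let $T$ be a finite non-empty set of \emph{centres}.
Suppose that each $t\in T$ gives each object $x$ an integer \emph{score} $f_t(x)$, where smaller is better.
Define
\[
L(x,T)=\min_{t\in T}f_t(x),\qquad s_t(x)=f_t(x)-L(x,T),
\]
and let $\pi(x,T)$ be a centre that attains the minimum.
We call $s_t(x)$ the \emph{slack} of $x$ at $t$.
Objects $x$ and $y$ are \emph{$\sigma$-close} if $|f_t(x)-f_t(y)|\le\sigma/2$ for all $t\in T$.
In that case the two minima also differ by at most $\sigma/2$, which gives the following.

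\begin{observation}\label{obs:main}
If $x$ and $y$ are $\sigma$-close, then $|s_t(x)-s_t(y)|\le\sigma$ for every $t\in T$.
In particular, $y$ has slack at most $\sigma$ at $\pi(x,T)$.
\end{observation}

As in the LCE setting, the loss does not depend on the quality of the best match.
Losses along a chain of classes will therefore be added, not multiplied.

\subsection{New Data Structure}

\begin{definition}\label{def:index}
Let $\lambda\ge1$ be an integer. A \emph{$\lambda$-index for length $b$} occupies $O(n\log^2n)$ words and provides
the following.
\begin{enumerate}
\item[(i)] An integer-valued pseudometric $d_b$ on $\W_b$, computable in $O(\log^2n)$ time per pair, such that
$\ed(x,y)\le d_b(x,y)\le\lambda\,\ed(x,y)$.
\item[(ii)] For each $g\in\Gamma$, a list of $O(\log n)$ partitions of $\W_b$, stored as arrays of part labels.
Every part has $d_b$-diameter at most $\lambda g$.
Any two windows with edit distance at most $g$ lie in the same part of at least one of these partitions.
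\end{enumerate}
\end{definition}

Our structure consists of a $\lambda$-index for every power of two $b\le n$, so its size is $O(n\log^3n)$.
Queries use only (i). Part (ii) is needed to build the indexes for larger lengths.

\subsection{Answering Queries}
\label{sec:query}

Let $x$ and $y$ be substrings of $S[0]\cdots S[n-1]$ with $|x|\le|y|$, and let $k=\ed(x,y)$.
If $x$ is empty, we return $|y|$.
Otherwise, let $y'=\pre_{|x|}(y)$ and let $b$ be the largest power of two with $b\le|x|$. We return
\[
K=|y|-|x|+d_b(\pre_b(x),\pre_b(y'))+2\,d_b(\suf_b(x),\suf_b(y')).
\]
Write $x=\pre_b(x)z$ and $y'=\pre_b(y')z'$.
The strings $z$ and $z'$ are equally long suffixes of $\suf_b(x)$ and $\suf_b(y')$, so
$\ed(z,z')\le2\,\ed(\suf_b(x),\suf_b(y'))$ by Lemma~\ref{lem:basic}(c).
Lemma~\ref{lem:basic}(a) now gives $k\le K$.
Conversely, $|y|-|x|\le k$ and $\ed(x,y')\le2k$, so each of the two pairs of windows has edit distance
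at most $4k$.
Hence $k\le K\le13\lambda k$, and the query takes $O(\log^2n)$ time.

\section{Building the Structure}
\label{sec:build}

Fix an integer $1\le\tau\le(\log n)^{1/4}$.
Let $F=\lceil n^{1/\tau}\rceil$, and let $B$ be the least power of two with $B\ge n^{1/\tau^2}$.
Then $2^{\sqrt{\log n}}\le B\le n^{2/\tau^2}$, so every polylogarithmic factor is $B^{O(1)}$.

A \emph{stage} takes an index for length $b$ and builds one for length $mb$, where $m\le B$.
It first constructs a sparse graph on $\W_{mb}$ whose distances approximate edit distance, and then converts
the graph into an index.
A stage loses a factor $O(\log^4n)$, and every length is reached in at most $\tau^2$ stages.

We begin with two tools.
We then define the scores used in a stage, construct the graph, and put the stages together.

\subsection{Common Tools}

The first tool turns Observation~\ref{obs:main} into a clustering.
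It brings all close pairs together without enumerating pairs.

\begin{lemma}\label{lem:cluster}
Given $N\ge1$ objects, a non-empty set $T$ of centres, all scores, and $\sigma\ge0$, we can compute in
$O(N|T|(1+\log N))$ time a set $C_t$ of objects for each $t\in T$ such that
\begin{enumerate}
\item[(a)] $\sum_t|C_t|\le2N$;
\item[(b)] $f_t(x)\le L(x,T)+(2+\log N)\sigma$ for all $x\in C_t$;
\item[(c)] any two $\sigma$-close objects belong to a common set $C_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Initially all objects are \emph{live}. Process the centres in any order.
For centre $t$, let $Z_a$ be the set of live objects with $s_t(x)\le a\sigma$.
Find the least integer $a\ge0$ with $|Z_{a+1}|\le2|Z_a|$, put $C_t=Z_{a+1}$, and kill the objects of $Z_a$.

An object is killed at most once, which gives (a).
If $a\ge1$, then $|Z_1|\ge1$ and $|Z_a|\ge2^{a-1}$.
Thus $a\le1+\log N$, which gives (b) and the time bound.
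Every object $x$ is dead once $\pi(x,T)$ has been processed, since its slack there is $0$.
For (c), consider the first centre $t$ that kills one of the two objects.
Both are live when $t$ is reached, and one is in $Z_a$.
By Observation~\ref{obs:main}, both are in $Z_{a+1}$.
\end{proof}

The second tool combines standard ball growing~\cite{AP,ABCP} with distances to part boundaries~\cite{Rao}.

\begin{lemma}\label{lem:graph}
Let $G$ be a graph on $\W_b$ with $E$ edges such that $\ed(x,y)\le\dist_G(x,y)\le\mu\,\ed(x,y)$ for all $x,y$.
Suppose that $E$, the integer $\mu$ and the weights are $n^{O(1)}$.
Then an $O(\mu\log^2n)$-index for length $b$ can be built in $O((n+E)\log^3n)$ time.
\end{lemma}
\begin{proof}
Contract all edges of weight $0$.
The vertices now correspond to the distinct strings spelled by $\W_b$, and distinct vertices are at distance at
least $1$.
The \emph{volume} of a vertex set is the sum of $1+\deg_G(v)$ over its members.

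\emph{Partitions.}
Fix a power of two $\rho\le2\mu n$.
A partition \emph{protects} $v$ if $\Ball_G(v,\rho)$ lies inside one part.
We build partitions until every vertex is protected by one of them.
To build the next one, call the vertices not yet protected \emph{open}, put $G'=G$, and repeat the following
while an open vertex $v$ exists.
Let $N_a=\Ball_{G'}(v,a\rho)$.
Find the least even $a\ge0$ such that $N_{a+2}$ has at most twice as many open vertices as $N_a$, and at most twice
its volume.
Make $N_{a+1}$ a part, delete it from $G'$, and close the open vertices of $N_{a+2}$.
The vertices that remain at the end become singleton parts.

Each rejected value of $a$ doubles one of two positive, non-decreasing, polynomially bounded quantities.
Hence $a=O(\log n)$, and all parts have $\dist_G$-diameter at most $\Lambda\rho$ for some integer
$\Lambda=O(\log n)$.

While a vertex $w$ is open, no vertex of $\Ball_G(w,\rho)$ has been deleted, and so
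$\Ball_G(w,\rho)=\Ball_{G'}(w,\rho)$.
Indeed, if $N_{a+1}$ is the first part to meet this ball, then $w\in N_{a+2}$ and $w$ is closed in the same step.
It follows that the open vertices of $N_a$ are protected by the part $N_{a+1}$.
They make up at least half of the vertices closed in that step, so $O(\log n)$ partitions suffice.
In each step, Dijkstra's algorithm explores $N_{a+2}$, whose volume is at most twice the volume deleted.
One partition therefore takes $O((n+E)\log n)$ time.
Over all $\rho$ there are $O(\log^2n)$ partitions.
We add the partition into singletons, and assign it $\rho=1$.

\emph{The pseudometric.}
For a partition $\mathcal P$ with parameter $\rho$, let $h(v)$ be the minimum of $\rho$ and the distance from $v$ to
the complement of its part.
One run of Dijkstra's algorithm inside each part, started from the edges that leave it, computes $h$.
Put $\delta_{\mathcal P}(v,w)=|h(v)-h(w)|$ if $v$ and $w$ share a part, and $\delta_{\mathcal P}(v,w)=h(v)+h(w)$ otherwise.
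This is the distance in a star with one ray per part, so it is a pseudometric.
In both cases $\delta_{\mathcal P}(v,w)\le2\,\dist_G(v,w)$.
We store all labels and all values of $h$, and define
\[
d_b=2\Lambda\max_{\mathcal P}\delta_{\mathcal P}\le4\Lambda\,\dist_G\le4\Lambda\mu\,\ed .
\]
For the lower bound, let $D=\dist_G(v,w)>0$.
If $D\le\Lambda$, the singleton partition gives $d_b(v,w)\ge D$.
Otherwise, take the largest power of two $\rho$ with $\Lambda\rho<D$, and a partition for $\rho$ that protects $v$.
Then $h(v)=\rho$ and $w$ is in another part, so $d_b(v,w)\ge2\Lambda\rho\ge D$.
Since $\dist_G\ge\ed$, this proves (i) of Definition~\ref{def:index}.

For (ii), use the singleton partition when $g=0$.
When $g\ge1$, use the partitions for the least power of two $\rho\ge\mu g$.
Two windows at edit distance at most $g$ share a part in any of these partitions that protects one of them.
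All parts have $d_b$-diameter at most $4\Lambda\cdot\Lambda\rho\le8\Lambda^2\mu g$.
\end{proof}

\subsection{Comparing Windows with Centres}
\label{sec:scores}

In this subsection and the next, we are given a $\lambda$-index for a power of two $b$, and a number $m=2^J$ with
$2\le m\le B$ and $mb\le n$.
We fix a threshold $r\in\Gamma$ with $r\le mb$, and put
\[
u=\max\{1,r/m\},\qquad \eta=u-1,\qquad H=\lceil3\log n\rceil+5,\qquad R=150\,JH\lambda r .
\]
Here $u$ is a sampling rate, and $\eta$ bounds the error of rounding down to a multiple of $u$.
Note that $u$ divides both $b$ and $r$, that $r/u\le m$, and that $m\eta\le r$.

For $0\le j\le J$, a \emph{centre of level $j$} is a sequence of $2^j$ windows from $\W_b$.
We identify it with their concatenation, which need not occur in $S$.
It gives a score to every window $x$ of length $2^jb$.
At level $0$ the score is $f_t(x)=\min\{R+1,d_b(t,x)\}$.

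At higher levels we must handle pieces of varying length, although $d_b$ only compares $b$-windows.
For this purpose we group the windows of a centre into pairs.
For a pair $p=(t',t'')$ and a fragment $y$, let $\Delta(y)=\bigl||y|-2b\bigr|$ and
\[
\psi_p(y)=\min\bigl\{\,2b+\Delta(y),\ \ d_b(t',\pre_b(y))+d_b(t'',\suf_b(y))+3\Delta(y)\,\bigr\},
\]
where the second term is omitted if $|y|<b$.
A centre $t$ of level $j\ge1$ consists of $s=2^{j-1}$ pairs $p_1,\dots,p_s$, and we define
\[
f_t(x)=\min\Bigl\{R+1,\ \min_{x=x_1\cdots x_s}\ \sum_{a=1}^s\psi_{p_a}(x_a)\Bigr\}.
\]
The inner minimum ranges over the splittings whose cuts are all multiples of $u$.

\begin{lemma}\label{lem:psi}
For all fragments $y$ and $y'$, we have $\ed(t't'',y)\le\psi_p(y)$ and
$|\psi_p(y)-\psi_p(y')|\le7\lambda\,\ed(y,y')$.
\end{lemma}
\begin{proof}
First, $\ed(t't'',y)\le\max\{2b,|y|\}\le2b+\Delta(y)$.
If $|y|\ge b$, then $\pre_b(y)\suf_b(y)$ arises from $y$ by inserting or deleting $\Delta(y)$ symbols.
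By Lemma~\ref{lem:basic}(a), the second term is also an upper bound on $\ed(t't'',y)$.

Let $k=\ed(y,y')$, so that $|\Delta(y)-\Delta(y')|\le k$.
By symmetry, it suffices to show $\psi_p(y')\le\psi_p(y)+7\lambda k$.
This is clear if $\psi_p(y)$ equals the first term, so suppose that it equals the second.
If $|y'|\ge b$, then Lemma~\ref{lem:basic}(c) and the triangle inequality for $d_b$ give
$\psi_p(y')\le\psi_p(y)+4\lambda k+3k$.
If $|y'|<b$, then $\Delta(y')>b$, and
\[
\psi_p(y')=2b+\Delta(y')\le3\Delta(y')\le3\Delta(y)+3k\le\psi_p(y)+3k. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:score}
Let $t,t'$ be centres of level $j$, and let $x,x',y$ be windows of length $2^jb$.
\begin{enumerate}
\item[(a)] If $f_t(x)\le R$, then $\ed(t,x)\le f_t(x)$.
\item[(b)] If $j<J$ and $x'$ starts right after $x$, then $f_{tt'}(xx')\le f_t(x)+f_{t'}(x')$.
\item[(c)] $|f_t(x)-f_t(y)|\le7\lambda\,(\ed(x,y)+2^j\eta)$.
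\item[(d)] $f_t(x)$ can be computed in $(B\lambda)^{O(1)}$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
For $j=0$, parts (a), (c) and (d) follow from Definition~\ref{def:index}, so assume $j\ge1$ in these parts.
Part (a) then follows from Lemmas~\ref{lem:psi} and~\ref{lem:basic}(a).

In (b) we may assume that both scores on the right are at most $R$, since no score exceeds $R+1$.
If $j=0$, use the second term of $\psi_{(t,t')}(xx')$, where $\Delta(xx')=0$.
If $j\ge1$, concatenate the two optimal splittings. This is allowed because $u$ divides $|x|$.

For (c), we bound $f_t(y)-f_t(x)$ and may again assume $f_t(x)\le R$.
Take an optimal splitting of $x$, split $y$ by Lemma~\ref{lem:basic}(b), and round each cut of $y$ down to a multiple of $u$.
Rounding preserves the order of the cuts, and each of the $s-1$ cuts changes two pieces by at most $\eta$ edits each.
The resulting splitting satisfies $\sum_a\ed(x_a,y_a)\le\ed(x,y)+2^j\eta$.
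Now apply Lemma~\ref{lem:psi} to each piece.

For (d), note that $\psi_p\ge\Delta$.
In a splitting of cost at most $R$, the $a$th cut is therefore within $R$ of $2ab$.
This leaves $O(R/u+1)=O(JH\lambda m)$ choices for each of fewer than $m$ cuts, and dynamic programming
finds the minimum.
\end{proof}

\subsection{Connecting Close Windows}
\label{sec:connect}

We describe a recursive procedure $\Connect(U)$ for a non-empty set $U\subseteq\W_{mb}$.
It creates edges so that any two windows of $U$ at edit distance at most $r$ are joined by a short path.
The procedure builds small classes $T_0,\dots,T_J$ of centres, doubling their length each time.
We will show that a close pair either is passed to a much smaller recursive call, or ends up near one centre of $T_J$.

Let $X\in U$ start at position $i$.
Its \emph{items of level $j$} are the triples $(X,a,e)$, where $0\le a<m/2^j$ and $e\in[-r..r]$ is a multiple of $u$.
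Such an item stands for the window of length $2^jb$ that starts at $i+a2^jb+e$, and has the scores of that window.
We call $X$ its \emph{owner}.
Each $X$ owns at most $m(2m+1)\le3m^2$ items per level.
The number $N$ of items of one level is thus at most $6n^3$, and $2+\log N\le H$.

A \emph{cluster} is a non-empty set of items of one level.
It is \emph{heavy} if it has more than $|U|/F$ items, and \emph{light} otherwise.
The procedure has four steps.
\begin{enumerate}
\item For each $g\in\Gamma$ and each partition for $g$ in the given index, group the items of level $0$ by their parts.
The groups are clusters.
From each heavy cluster, put the window of one item into $T_0$.
\item For $j=1,\dots,J$, let $\hat T_j=\{tt'\mid t,t'\in T_{j-1}\}$.
If $\hat T_j$ is non-empty, then for each $g\in\Gamma$ apply Lemma~\ref{lem:cluster} to the items of level $j$, with
centres $\hat T_j$ and
\[
\sigma=14\lambda\,(g+2^j\eta).
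\]
The non-empty sets $C_t$ are clusters.
Let $T_j$ consist of the centres $t\in\hat T_j$ for which $C_t$ is heavy for at least one $g$.
\item For each light cluster of any level, call $\Connect$ on the set of owners of its items.
\item For each $t\in T_J$, let $V_t=\{X\in U\mid f_t(X)\le R\}$.
If $V_t$ is non-empty, join one of its members to all the others by edges of weight $2R$.
\end{enumerate}

\begin{lemma}\label{lem:correct}
Every edge created by $\Connect(U)$ joins two windows at edit distance at most $2R$.
Any $X,Y\in U$ with $\ed(X,Y)\le r$ are joined by a path of weight at most $4R$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{lem:score}(a) and the triangle inequality.

We prove the second by induction on $|U|$.
If some light cluster contains items of both $X$ and $Y$, then both windows are passed to one call on
at most $|U|/F<|U|$ windows, and we are done.
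So assume that \emph{every cluster containing items of both $X$ and $Y$ is heavy}.
We show that $X,Y\in V_t$ for some $t\in T_J$.

\emph{Matching the items.}
For each level $j$, split $X$ into blocks $x_{j,a}$ of length $2^jb$, where $0\le a<m/2^j$.
These are the items $(X,a,0)$.
Split $Y$ into pieces $y_{j,a}$ by Lemma~\ref{lem:basic}(b), and let $k_{j,a}=\ed(x_{j,a},y_{j,a})$.
For every $j$,
\begin{equation}\label{eq:sums}
\sum_a k_{j,a}\le r\qquad\text{and}\qquad\sum_a2^j\eta=m\eta\le r .
\end{equation}
The piece $y_{j,a}$ starts in $Y$ at an offset $a2^jb+e_0$ with $|e_0|\le r$.
Round $e_0$ down to a multiple $e$ of $u$. Since $u$ divides $r$, the triple $(Y,a,e)$ is an item, and we denote it by $y'_{j,a}$.
Its window arises from $y_{j,a}$ by changing the length by at most $k_{j,a}$ and then shifting by at most $\eta$.
Hence $\ed(x_{j,a},y'_{j,a})\le2k_{j,a}+2\eta$.
Let $g_{j,a}$ be the least element of $\Gamma$ that is at least $\ed(x_{j,a},y'_{j,a})$. Then
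\begin{equation}\label{eq:g}
g_{j,a}\le4\,(k_{j,a}+\eta).
\end{equation}

\emph{Following the best matches.}
We show by induction on $j$ that $T_j$ is non-empty, and we bound
\[
\Phi_j=\sum_aL(x_{j,a},T_j).
\]
At level $0$, Definition~\ref{def:index}(ii) places $x_{0,a}$ and $y'_{0,a}$ in a common cluster for $g_{0,a}$.
This cluster is heavy, so one of its windows is in $T_0$, and $L(x_{0,a},T_0)\le\lambda g_{0,a}$.
By~\eqref{eq:sums} and~\eqref{eq:g}, we get $\Phi_0\le8\lambda r$.

Let $j\ge1$. Then $\hat T_j$ is non-empty.
By Lemma~\ref{lem:score}(c), the items $x_{j,a}$ and $y'_{j,a}$ are $\sigma$-close for the value of $\sigma$ used
with $g=g_{j,a}$.
By Lemma~\ref{lem:cluster}(c), they share a cluster $C_t$.
It is heavy, so $t\in T_j$, and Lemma~\ref{lem:cluster}(b) and~\eqref{eq:g} give
\[
L(x_{j,a},T_j)\le L(x_{j,a},\hat T_j)+14H\lambda\,(4k_{j,a}+5\cdot2^j\eta).
\]
The concatenation of the best matches of the two halves of $x_{j,a}$ belongs to $\hat T_j$.
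Lemma~\ref{lem:score}(b) therefore gives
\[
L(x_{j,a},\hat T_j)\le L(x_{j-1,2a},T_{j-1})+L(x_{j-1,2a+1},T_{j-1}).
\]
Summing over $a$ and using~\eqref{eq:sums}, we obtain $\Phi_j\le\Phi_{j-1}+126H\lambda r$.

At level $J$ the only block is $X$.
For $t=\pi(X,T_J)$, we thus have $f_t(X)=\Phi_J\le(8+126JH)\lambda r$.
Lemma~\ref{lem:score}(c) gives $f_t(Y)\le f_t(X)+14\lambda r$.
Both scores are at most $R$, so $X,Y\in V_t$, and at most two edges of weight $2R$ join them.
\end{proof}

\begin{lemma}\label{lem:time}
$\Connect(\W_{mb})$ runs in $n^{1+O(1/\tau)}\lambda^{O(1)}$ time.
\end{lemma}
\begin{proof}
Consider one call.
Step~1 uses $O(\log^2n)$ partitions, and Step~2 applies Lemma~\ref{lem:cluster} $O(\log^2n)$ times.
Each of these produces clusters of total size at most $6m^2|U|$.
All clusters together therefore have size at most $A|U|$, where $A=O(m^2\log^2n)=B^{O(1)}$.

It follows that at most $AF$ clusters are heavy, so $|T_j|\le AF$ and $|\hat T_j|\le(AF)^2$ for all $j$.
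Step~1 is done by sorting labels.
Steps~2 and~4 compute one score for each item and centre.
By Lemmas~\ref{lem:cluster} and~\ref{lem:score}(d), the call takes $|U|(BF\lambda)^{O(1)}$ time, not counting recursive calls.

The sets passed to the recursive calls have total size at most $A|U|$, and each has size at most $|U|/F$.
Since $F^{\tau+2}>2n$, no call has depth greater than $\tau+1$.
The sum of $|U|$ over all calls is thus at most
\[
2n\,(\tau+2)A^{\tau+1}=nB^{O(\tau)}=n^{1+O(1/\tau)} .
\]
Finally, $BF=n^{O(1/\tau)}$.
\end{proof}

\subsection{Construction for All Lengths}

To complete a stage, run $\Connect(\W_{mb})$ for every $r\in\Gamma$ with $r\le mb$, and let $G$ be the graph of all edges
created.
By Lemma~\ref{lem:correct} and the triangle inequality, $\dist_G\ge\ed$.
For two windows at edit distance $k$, the least threshold $r\ge k$ is at most $\min\{2k,mb\}$, and its run joins them by a path
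of weight at most $4R\le1200JH\lambda k$.
This includes the case $k=r=R=0$.
Lemma~\ref{lem:graph} now applies with $\mu=O(\lambda\log^2n)$ and gives an $O(\lambda\log^4n)$-index for length $mb$.

To start, sort the windows of length $1$, chain equal symbols by edges of weight $0$, and join one window to all
others by edges of weight $1$.
This graph satisfies Lemma~\ref{lem:graph} with $\mu=2$.
We then treat the powers of two $2\le\ell\le n$ in increasing order.
For each $\ell$ we run one stage, with $b$ the largest power of $B$ below $\ell$ and $m=\ell/b$.

Each index is at most $\lceil\log_Bn\rceil\le\tau^2$ stages away from length $1$, so all of them have
$\lambda=(\log n)^{O(\tau^2)}$.
Since $\tau^3\log\log n=O(\log n)$, we have $\lambda=n^{O(1/\tau)}$.
In particular, all numbers fit in $O(1)$ words and the size assumptions of Lemma~\ref{lem:graph} hold.
By Lemmas~\ref{lem:graph} and~\ref{lem:time}, the $O(\log n)$ stages take $n^{1+O(1/\tau)}$ time in total.
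With the query algorithm of Section~\ref{sec:query}, we have proved the following.

\begin{theorem}\label{thm:main}
Let $S$ be a string of length $n$ and let $1\le\tau\le(\log n)^{1/4}$ be an integer.
In $n^{1+O(1/\tau)}$ time, one can deterministically build a data structure of $O(n\log^3n)$ words with the following property.
Given the endpoints of two substrings $x$ and $y$ of $S$, it returns in $O(\log^2n)$ time an integer $K$ with
$\ed(x,y)\le K\le\alpha\,\ed(x,y)$, where $\alpha=(\log n)^{O(\tau^2)}$.
\end{theorem}

To compare two strings, we preprocess their concatenation and ask one query.
The choices $\tau=\Theta(1/\epsilon)$ and $\tau=\lfloor\log\log n\rfloor$ give the bounds of Table~\ref{table:comparison}.

\begin{corollary}\label{cor:main}
The edit distance of two strings of total length $n$ can be approximated deterministically within a factor
$(\log n)^{O(1/\epsilon^2)}$ in $O(n^{1+\epsilon})$ time, for every fixed $0<\epsilon<1$.
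It can also be approximated deterministically within a factor $2^{O((\log\log n)^3)}$ in $n^{1+O(1/\log\log n)}$ time.
\end{corollary}

\section{Applications}
\label{sec:appl}

Theorem~\ref{thm:main} also yields an edit script, by a recursion in the style of Charikar et al.~\cite{CGKK}.
Let $k=\ed(x,y)$ and let $K$ be its estimate.
If $|x|\le1$, align the two strings optimally in $O(|y|+1)$ time.
Otherwise, split $x$ into $F$ pieces of length at most $\lceil|x|/F\rceil$, and let $u=\max\{1,\lfloor K/(\alpha F)\rfloor\}$.
Consider the splittings of $y$ whose cuts are multiples of $u$ and lie within $K+u$ of the corresponding cuts of $x$.
There are $O(\alpha F)$ choices per cut, so $(\alpha F)^{O(1)}$ queries and dynamic programming find the splitting with
the least sum of estimates.
Since $F(u-1)\le k$, rounding the splitting of Lemma~\ref{lem:basic}(b) shows that this sum is at most $3\alpha k$.
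We recurse on the $F$ pairs of pieces.
The depth is at most $\tau$, so in $n^{1+O(1/\tau)}$ time we obtain a script with at most
$(3\alpha)^\tau k=(\log n)^{O(\tau^3)}k$ edits.

The structure also answers LCE queries that allow $k$ edits.
Given two suffixes, let $k_\ell$ be the edit distance of their prefixes of length $\ell$, and let $K_\ell$ be its estimate.
Binary search finds, in $O(\log^3n)$ time, a length $\ell$ with $K_\ell\le2\alpha k$ such that either one suffix has length
$\ell$ or $K_{\ell+1}>2\alpha k$.
In the second case $k_{\ell+1}>2k$, and Lemma~\ref{lem:basic}(c) gives $k_{\ell'}>k$ for all $\ell'>\ell$.
Thus the extension returned needs at most $2\alpha k$ edits, and is at least as long as every extension that needs at most $k$.
For $k=0$ this is an ordinary LCE query.

Finally, let $P$ be a pattern and $Q$ a text.
For each suffix of $Q$, its prefix of length $|P|$, or the whole suffix if it is shorter, is at most twice as far from $P$
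as its closest prefix.
One query per position on the string $PQ$ therefore approximates the cost of the best occurrence of $P$ starting at
every position of $Q$.
The factor is $2\alpha$, the total time is $n^{1+O(1/\tau)}$ for $n=|PQ|$, and no randomness is used.

\end{document}
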